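\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,tabularx,array}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calC}{\mathcal{C}}

\title{A Tight Round Lower Bound for Correlated Equilibrium\\
with Subexponential Messages}
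\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many rounds of communication a large group of players needs
to find an approximate correlated equilibrium when each knows only her own
payoffs. Local computation is unrestricted, and messages may have any length
subexponential in the number $n$ of players. As $n\to\infty$, the best
accuracy attainable in $R$ rounds is exactly the minimax weighted average
regret of one online learner over $R+1$ steps. This holds for every finite
action set and every class of deviations. In particular, accuracy $\eps$ in
two-action games takes
\[
  \frac{1+o(1)}{2\pi\eps^{2}}
\]
rounds. With $m$ actions, coarse correlated equilibrium takes
$\Theta(\eps^{-2}\log m)$ rounds, and correlated equilibrium takes
$2^{\Omega(1/\eps)}$ rounds when $m$ is large. For two actions and
polynomial-length messages we also treat every $n$: the round complexity is
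$\min\{n,\eps^{-2}\}$ up to logarithmic factors.
\end{abstract}

\section{Introduction}

Players who know only their own payoffs can reach an approximate correlated
equilibrium by running no-regret algorithms against one another
\cite{FV97,HMC00,BM07}. With two actions each, accuracy $\eps$ is reached after
\[
  O(\eps^{-2})
\]
rounds, however many players there are. Hart and Mansour~\cite{HM10} asked how
long an arbitrary uncoupled procedure needs to reach equilibrium. They
measured time in bits and showed that polynomially many bits suffice even for
an exact correlated equilibrium. This leaves open the number of rounds in
which those bits must be exchanged. Adversarial regret lower bounds do not
answer the question, because the game is fixed and each player can inspect
her entire payoff function before she speaks. With few players, much faster
procedures do exist.

We answer the question for many players: no protocol with subexponential
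messages improves on online learning, even by a constant factor. The obstacle
to embedding an online adversary in a game is that a player could read its
future moves from her own payoffs. We store these moves along a hidden path
in a large public tree. Each player holds her own coordinate of each move,
among many private decoys. A martingale test applied to the action profile
decides where on the path the payoffs are read. A player has too many decoys
to describe, yet any one profile activates the decoys of only a small
fraction of the players.

\section{Related work and status of the problem}

\paragraph{Learning in games.}
Regret in self-play can grow much more slowly than adversarial regret
\cite{SALS15,DFG21}, and can even stay bounded~\cite{LFO26}. Soleymani and
Piliouras~\cite{SP26} obtain regret $O(\sqrt n\log m)$ with $n$ players and
$m$ actions. Lower bounds for learning dynamics in matrix games are given by
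Daskalakis, Deckelbaum, and Kim~\cite{DDK11} and by Tsuchiya~\cite{Tsu26}.
Anagnostides, Kalavasis, and Sandholm~\cite{AKS24} ask how many iterations
are needed to approximate a correlated equilibrium, and give evidence of
computational barriers. These results do not constrain players with unlimited
computation who may send arbitrary messages and output an arbitrary
distribution.

\paragraph{Communication and queries.}
The protocol of~\cite{HM10} runs the ellipsoid method of Papadimitriou and
Roughgarden~\cite{PR08}; see also~\cite{JLB15}. Lower bounds for correlated
equilibrium count bits in two-player games~\cite{GK17} or payoff queries
\cite{HN13,BB13}. Since polynomially many bits suffice in total, a bound on
total communication cannot exclude even one round of polynomial-length
messages. Limited interaction has been studied for approximate Nash
equilibria of two-player games~\cite{GP13} and for allocation problems
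\cite{DNO14,ANRW15}. We know of no earlier superconstant round lower bound
for correlated equilibrium that allows messages of arbitrary polynomial
length.

\paragraph{Techniques from earlier work.}
Our communication problem is a form of pointer chasing~\cite{NW93} in which
the pointers are hidden, as in~\cite{ACK19}. The information bound for one
pointer is of the hide-and-seek type used by Shamir~\cite{Sha14}. Chains of
random vectors are standard in lower bounds for parallel optimization
\cite{Nem94,DG20}. Our two-action construction opens a link when play
correlates with a hidden sign vector, and our analysis uses reference laws
that do not depend on the next link. Jin~\cite{Jin26} uses both devices for
stochastic gradients. The stochastic description of minimax regret follows
Abernethy et al.~\cite{AABR09}.

\begin{table}[t]
\centering
\small
\caption{Rounds needed for accuracy $\eps$ in $n$-player two-action games.}
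\vspace{5pt}
\begin{tabularx}{\textwidth}{@{}>{\raggedright\arraybackslash}p{0.27\textwidth}
>{\raggedright\arraybackslash}p{0.27\textwidth}X@{}}
\toprule
Method or result & Rounds & Scope \\
\midrule
No-regret learning \cite{HMC00,Cov65} & $O(\eps^{-2})$ &
Upper bound, independent of $n$. \\
Optimistic learning \cite{SP26} & $O(\sqrt n/\eps)$ &
Upper bound, better when $n\ll\eps^{-2}$. \\
Cutting planes \cite{PR08,HM10} & $O(n\log(1/\eps))$ &
Upper bound; this variant is proved in Section~\ref{sec:complete}. \\
Theorem~\ref{thm:main} & $(1+o(1))/(2\pi\eps^2)$ &
Optimal among protocols with $2^{o(n)}$-bit messages, as $n\to\infty$. \\
Theorem~\ref{thm:binary} & $\Omega(\min\{\eps^{-2},n/\log n\})$ &
Lower bound for all protocols with polynomial-length messages. \\
\bottomrule
\end{tabularx}
\end{table}

\section{Notation and the communication model}

Logarithms are natural, $[m]=\{1,\ldots,m\}$, and $\Delta_m$ is the set of
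distributions on $[m]$. We write $S_T$ for a sum of $T$ independent fair
signs. A game has $n$ players, $m\ge2$ actions per player, and payoffs
$u_i:[m]^n\to[0,1]$. For a nonempty set $\Phi$ of maps $[m]\to[m]$ and a
distribution $\mu$ on profiles, put
\[
 \gap_\Phi(\mu)=\max_{i\in[n]}\max_{\phi\in\Phi}\
 \E_{a\sim\mu}\bigl[u_i(\phi(a_i),a_{-i})-u_i(a)\bigr].
\]
If $\gap_\Phi(\mu)\le\eps$, then $\mu$ is an $\eps$-approximate
$\Phi$-equilibrium~\cite{GJ03}. The constant maps give coarse correlated
equilibrium, and the set of all maps gives correlated equilibrium. With two
actions we use the constant maps. In that case the two exact notions
coincide, and allowing all maps at most doubles a nonnegative gap.

\begin{definition}[Protocol]
In an \emph{$(R,b)$-protocol}, player $i$ is given the whole function $u_i$.
In each of $R$ rounds, all players simultaneously broadcast $b$ bits each. A
message is an arbitrary function of the sender's payoffs, the earlier rounds,
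and public and private coins. The output is a distribution $\mu$ on $[m]^n$
determined by the transcript and the public coins.
\end{definition}

The benchmark is a single online learner. At step $t$ it chooses
$x_t\in\Delta_m$ as a function of the earlier reward vectors
$r_1,\ldots,r_{t-1}\in[0,1]^m$. For weights $w\in[0,\infty)^T$, define
\begin{equation}
 \Reg_\Phi(w)=\inf_{\text{learner}}\ \sup_{r_1,\ldots,r_T}\ \max_{\phi\in\Phi}\
 \sum_{t=1}^Tw_t\sum_{\alpha\in[m]}x_t(\alpha)
 \bigl[r_t(\phi(\alpha))-r_t(\alpha)\bigr].
 \label{eq:regret}
\end{equation}
The usual minimax regret $\Reg_\Phi(T)$ is the case $w=(1,\ldots,1)$. The
\emph{minimax weighted average regret} is
\[
 \rho_\Phi(T)=\inf_{w\in\Delta_T}\Reg_\Phi(w).
\]
By Lemma~\ref{lem:dual}, it is within a factor of two of $\Reg_\Phi(T)/T$.

\begin{remark}[Scope]
The output need not be sparse, and it need not be an average of strategies
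that were played. It must, however, be public when the last round ends. The
exact correspondence between $R$ rounds and $R+1$ online steps refers to this
convention.
\end{remark}

\section{Main results}

Throughout, $C$ denotes a sufficiently large absolute constant.

\begin{theorem}[Rounds and online regret]
\label{thm:main}
Fix $m\ge2$, a deviation set $\Phi$, an integer $R\ge0$, and $0<\delta\le1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $n$, a deterministic $(R,b)$-protocol with
$b=O(m\log(m/\delta))$ achieves $\gap_\Phi(\mu)\le\rho_\Phi(R+1)+\delta$ in
every game.
\item Suppose that $b\ge1$ and
\begin{equation}
 n\ge C\Bigl(\frac{R+1}{\delta}\Bigr)^{3}\bigl(m+\log(nb)\bigr)\log m .
 \label{eq:players}
\end{equation}
For every randomized $(R,b)$-protocol there is an $n$-player game in which
\[
 \gap_\Phi(\mu)\ge\rho_\Phi(R+1)-\delta
\]
with probability at least $1-\delta$.
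\end{enumerate}
\end{theorem}

For fixed $m,R,\delta$, condition \eqref{eq:players} allows $b=2^{\Omega(n)}$.
Let $R_\Phi(\eps)$ be the least $R$ for which there are $(R,b)$-protocols,
one for each $n$ and with $\log b=o(n)$, that achieve gap at most $\eps$ with
probability at least $1/2$ in every game.

\begin{corollary}
\label{cor:rates}
The following hold for all sufficiently small $\eps$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item With two actions, $R_\Phi(\eps)=(1+o(1))/(2\pi\eps^2)$ as $\eps\to0$.
\item For coarse correlated equilibrium,
$R_\Phi(\eps)=\Theta(\eps^{-2}\log m)$.
\item For correlated equilibrium, $R_\Phi(\eps)\ge2^{\Omega(1/\eps)}$ once
$m$ is large enough in terms of $\eps$.
\end{enumerate}
\end{corollary}

With two actions, a second construction needs nearly the fewest players
possible.

\begin{theorem}[Two actions and any number of players]
\label{thm:binary}
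Let $m=2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $0<\eps\le1$, a deterministic protocol with $b=O(\log(2/\eps))$
achieves gap at most $\eps$ in $O(\min\{\eps^{-2},\,n\log(2/\eps)\})$ rounds.
\item If $b\ge1$ and $n\ge C(R+1)\log(2nb)$, then for every randomized
$(R,b)$-protocol there is an $n$-player game in which the gap is at least
$1/(32\sqrt{R+1})$ with probability at least $9/10$. Accuracy $\eps$
therefore requires
\[
 R+1=\Omega\Bigl(\min\Bigl\{\frac1{\eps^2},\ \frac n{\log(2nb)}\Bigr\}\Bigr).
\]
\end{enumerate}
\end{theorem}

\paragraph{Proof roadmap.}
We put $T=R+1$ in both lower bounds.

\begin{enumerate}[leftmargin=*,itemsep=4pt]
\item Section~\ref{sec:dual} finds a random reward sequence and a random
deviation. At every step, the deviation gains at least $\rho_\Phi(T)$ on
average against any action chosen from the past.

\item Section~\ref{sec:path} defines a path of length $T$ hidden in the
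players' private tables. After $T-1$ rounds, its last step cannot be confined
to a short list.

\item Section~\ref{sec:split} turns tests on the action profile into payoffs,
in such a way that a deviating player does not alter the tests that apply to
her.

\item Section~\ref{sec:tree} places independent copies of the reward sequence
along the hidden path. The players gain almost $\rho_\Phi(T)$ on average at
every profile that does not expose the last step, and each profile exposes
only a short list of candidates.

\item Section~\ref{sec:binary} replaces the tree by layers of sign vectors
when $m=2$. Section~\ref{sec:complete} gives the protocols and proves the
corollary.
\end{enumerate}

\section{The hard reward sequence}
\label{sec:dual}

A protocol may put all of its output mass on a single stage of our
construction. We therefore need an adversary that is hard at every step
separately. Optimizing over the weights in $\rho_\Phi$ provides exactly this.

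For a law $\nu$ of $(r_1,\ldots,r_T,\phi)\in(\{0,1\}^m)^T\times\Phi$, let
\[
 \gamma_t(\nu)=\E\Bigl[\min_{\alpha\in[m]}
 \E\bigl[r_t(\phi(\alpha))-r_t(\alpha)\bigm|r_{<t}\bigr]\Bigr].
\]

\begin{lemma}[Dual form of the benchmark]
\label{lem:dual}
For every $T\ge1$,
\[
 \rho_\Phi(T)=\max_\nu\min_{t\in[T]}\gamma_t(\nu),
 \qquad
 \frac{\Reg_\Phi(T)}{2T-1}\le\rho_\Phi(T)\le\frac{\Reg_\Phi(T)}{T}.
\]
\end{lemma}

\begin{proof}
Restricting the rewards in \eqref{eq:regret} to $\{0,1\}^m$ does not change
the value. Indeed, given a learner for binary rewards, round each $r_t$
independently to a binary vector with mean $r_t$, and play the expectation of
the learner's choice. For each fixed $\phi$, the resulting regret is the
expected regret on the rounded sequence.

The learners for binary rewards form a finite product of simplices, and the
regret against a fixed $(r_1,\ldots,r_T,\phi)$ is linear in the learner. The
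minimax theorem gives
\[
 \Reg_\Phi(w)=\max_\nu\sum_{t=1}^Tw_t\gamma_t(\nu).
\]
Each $\gamma_t$ is a sum, over histories, of minima of linear functions of
$\nu$, so it is continuous and concave. A second application of the minimax
theorem, now to $w$ and $\nu$, proves the identity.

The upper bound follows by taking uniform weights. For the lower bound,
choose $\nu$ with $\sum_t\gamma_t(\nu)=\Reg_\Phi(T)$. For $|j|<T$, let
$\nu_j$ be the law of $(r_{1+j},\ldots,r_{T+j},\phi)$, where rewards with
index outside $[T]$ are zero. If $t+j\in[T]$, then
$\gamma_t(\nu_j)\ge\gamma_{t+j}(\nu)$ by Jensen's inequality, since the
conditioning is coarser. Otherwise $\gamma_t(\nu_j)=0$. By concavity, the
uniform mixture of the $2T-1$ laws $\nu_j$ has
$\gamma_t\ge\Reg_\Phi(T)/(2T-1)$ for every $t$.
\end{proof}

\section{A path that is revealed one step per round}
\label{sec:path}

This section contains the whole communication argument. It is stated for
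abstract tables so that both constructions can use it.

\begin{definition}[Hidden path]
\label{def:path}
The following data are public.
\begin{itemize}[leftmargin=*]
\item Disjoint finite sets of cells $\calC_0,\ldots,\calC_{T-1}$, and maps
$c_k:[M]^k\to\calC_k$. For $k\ge1$, the map $c_k$ is injective in its last
argument.
\item A finite alphabet $\Sigma$ and, for each player $i$ and cell $c$, a
background law $q_{i,c}$ that gives every symbol probability at least $p>0$.
\item Maps $y_{i,k}:[M]^{k+1}\to\Sigma$ for $i\in[n]$ and $0\le k<T$.
\end{itemize}
The path $V$ is uniform on $[M]^T$. Player $i$ receives a table $X_i$ with
one symbol per cell. In each layer $k$, one entry is \emph{planted}:
\[
 X_i\bigl(c_k(V_{\le k})\bigr)=y_{i,k}(V_{\le k+1}).
\]
Given $V$, all other entries of all tables are independent and follow their
background laws.
\end{definition}

Once $V_{\le k}$ is public, the players can announce the planted symbols of
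layer $k$, and these may identify $V_{k+1}$. The next lemma shows that they
cannot advance faster.

\begin{lemma}[The last step stays hidden]
\label{lem:path}
Let $\Pi$ be the transcript of a deterministic $(T-1,b)$-protocol run on the
tables. Suppose $\psi(v,\pi)\in[0,1]$ satisfies
$\sum_{v_T\in[M]}\psi(v,\pi)\le s$ for all $v_{<T}$ and $\pi$. Then
\[
 \E\,\psi(V,\Pi)\le\frac1M\Bigl(2s+\frac{4n^4T^5b}{p^4}\Bigr).
\]
\end{lemma}

\begin{proof}
\emph{Reference laws.}
Given $V=v$ and $0\le k\le T$, let $P_i^k$ be the law of a table for player
$i$ in which only layers $0,\ldots,k-1$ are planted. It depends on $v$ only
through $v_{\le k}$, and $P_i^T$ is the true law. The law $P_i^{k+1}$ is
$P_i^k$ conditioned on the value of one background entry. Hence
$P_i^{k+1}\le P_i^k/p$.

For a transcript $\pi$, let $\calX_{i,\ell}$ be the set of tables with which
player $i$ would send her messages in rounds $1,\ldots,\ell$ of $\pi$, when
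shown the preceding rounds of $\pi$. The set $\calX_{i,0}$ contains all
tables. Put $\eta=1/(2nT)$, so that $(1+\eta)^{nT}<2$. For
$1\le\ell\le k\le T-1$, call the triple $(i,\ell,k)$ \emph{bad} for $(v,\pi)$
if
\[
 P_i^{k+1}(\calX_{i,\ell})>(1+\eta)P_i^k(\calX_{i,\ell}).
\]
If no triple with middle index $\ell$ is bad, then
\begin{equation}
 P_i^T(\calX_{i,\ell})\le(1+\eta)^TP_i^\ell(\calX_{i,\ell})
 \qquad\text{for every }i.
 \label{eq:good}
\end{equation}
For $\ell=0$ this holds trivially.

\emph{No bad triple.}
In this case,
\[
 \Prob(\Pi=\pi\mid V=v)=\prod_iP_i^T(\calX_{i,T-1})
 \le2\prod_iP_i^{T-1}(\calX_{i,T-1}).
\]
The last product is a probability distribution over $\pi$ that does not
depend on $v_T$. Such pairs $(v,\pi)$ therefore contribute at most $2s/M$ to
$\E\psi$.

\emph{The first bad round.}
If some triple is bad, take the least such $\ell$, any player $i$ with a bad
triple in that round, and then the greatest $k$. It is thus enough to bound,
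for each $(i,\ell,k)$, the probability of the following event $E$: the triple
$(i,\ell,k)$ is bad, no $(i,\ell,k')$ with $k'>k$ is bad, and no triple with
middle index $\ell-1$ is bad.

Let $\sigma$ consist of the first $\ell-1$ rounds together with the message
of player $i$ in round $\ell$. The event $E$ is determined by $(v,\sigma)$.
On $E$ we have
\[
 P_i^T(\calX_{i,\ell})\le(1+\eta)^TP_i^{k+1}(\calX_{i,\ell})
 \le(1+\eta)^Tp^{-1}P_i^k(\calX_{i,\ell}).
\]
Applying \eqref{eq:good} to the other players in round $\ell-1$ gives
\begin{equation}
 \Prob(\sigma\mid V=v)
 =P_i^T(\calX_{i,\ell})\prod_{j\ne i}P_j^T(\calX_{j,\ell-1})
 \le\frac2p\,P_i^k(\calX_{i,\ell})\prod_{j\ne i}P_j^{\ell-1}(\calX_{j,\ell-1}).
 \label{eq:change}
\end{equation}

Fix $v_{<k}$. Since $\ell\le k$, this fixes every $P_j^{\ell-1}$. It also
fixes $P_i^k$, except for the symbol $y\in\Sigma$ planted in layer $k-1$. For
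each $y$, let $Q_y$ be the experiment in which the tables are drawn
independently from these laws. The right side of \eqref{eq:change} is
$(2/p)Q_y(\sigma)$ with $y=y_{i,k-1}(v_{\le k})$. No experiment $Q_y$
involves $v_k$.

Under $Q_y$, the conditional law of $X_i$ given $\sigma$ is its prior law
conditioned on $\calX_{i,\ell}$. Write $c=c_k(v_{\le k})$ and
$y'=y_{i,k}(v_{\le k+1})$. Whenever $Q_y(\sigma)>0$, Bayes' rule gives
\[
 \frac{P_i^{k+1}(\calX_{i,\ell})}{P_i^k(\calX_{i,\ell})}
 =\frac{Q_y(X_i(c)=y'\mid\sigma)}{q_{i,c}(y')}.
\]
On $E$, the conditional law of $X_i(c)$ is therefore at total variation
distance more than $\eta p$ from $q_{i,c}$. By Pinsker's and Markov's
inequalities, the $Q_y$-probability of such a $\sigma$ is at most
$I_y(X_i(c);\sigma)/(2\eta^2p^2)$, where $I_y$ is mutual information under
$Q_y$.

As $v_k$ varies, $c$ runs over $M$ distinct cells whose entries are
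independent under $Q_y$. Since $\sigma$ has at most $nTb$ bits,
\[
 \sum_{v_k\in[M]}I_y\bigl(X_i(c_k(v_{\le k}));\sigma\bigr)
 \le I_y(X_i;\sigma)\le nTb .
\]
Average over $v_k$, and sum over the at most $1/p$ symbols $y$. This yields
\[
 \Prob(E)\le\frac2p\cdot\frac1p\cdot\frac{nTb}{2\eta^2p^2M}
 =\frac{4n^3T^3b}{p^4M}.
\]
There are at most $nT^2$ triples, and the lemma follows.
\end{proof}

\section{Turning tests on the profile into payoffs}
\label{sec:split}

We want each player's reward vector to be selected by tests on the profile.
Near a threshold, her own deviation could change the result of a test. To
prevent this, the tests observe a random half of the players and the other
half is paid.

Let $O$ be a uniformly random subset of $[n]$. A \emph{reward rule} for
player $i$ maps $(O,a_O)$ to a vector $G_i\in[0,1]^m$, which we regard as a
function on $[m]$. It defines the payoff
\begin{equation}
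 u_i(a)=\E_O\bigl[G_i(a_i)\bigm|i\notin O\bigr].
 \label{eq:payoff}
\end{equation}
Given distributions $\lambda_1,\ldots,\lambda_n$ on $\Phi$, put
\begin{align*}
 \gain_i(G,\alpha)&=\E_{\phi\sim\lambda_i}G(\phi(\alpha))-G(\alpha),\\
 A(a)&=\frac1n\sum_{i=1}^n\E_{\phi\sim\lambda_i}
 \bigl[u_i(\phi(a_i),a_{-i})-u_i(a)\bigr].
\end{align*}
Both quantities lie in $[-1,1]$, and $\gap_\Phi(\mu)\ge\E_\mu A$.
Consequently, if $x\le1$ and $A\ge x$ outside a set $D$ of profiles, then
\begin{equation}
 \gap_\Phi(\mu)\ge x-2\mu(D).
 \label{eq:certificate}
\end{equation}

A \emph{statistic} $h$ is a family of functions $h_i:[m]\to[-2,2]$. Its value
and its observed value at $a$ are
\[
 h(a)=\frac1n\sum_{i=1}^nh_i(a_i),
 \qquad
 \widehat h(a)=\frac2n\sum_{i\in O}h_i(a_i).
\]
Given a finite family $\calH$ of statistics and $\tau>0$, call $O$
\emph{accurate} for $a$ if $|\widehat h(a)-h(a)|\le\tau$ for every
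$h\in\calH$.

\begin{lemma}[Splitting the players]
\label{lem:split}
Fix a profile $a$ and numbers $x\le1$ and $\zeta\ge0$. Suppose that for every
accurate $O$ there is $h\in\calH$ such that $h(a)\ge x$, and such that
$\gain_i(G_i,a_i)=h_i(a_i)$ for all but $\zeta n$ players, with every
$|h_i|\le1$. Then
\[
 A(a)\ge x-\tau-4\zeta-6|\calH|e^{-n\tau^2/8}.
\]
\end{lemma}

\begin{proof}
When $i\notin O$, the vector $G_i$ does not depend on $a_i$. Thus
\[
 A(a)=\E_O\Bigl[\frac2n\sum_{i\notin O}\gain_i(G_i,a_i)\Bigr].
\]
The bracket is always at least $-2$. For accurate $O$ it is at least
\[
 \frac2n\sum_{i\notin O}h_i(a_i)-4\zeta
 =2h(a)-\widehat h(a)-4\zeta\ge x-\tau-4\zeta .
\]
Finally, $\widehat h(a)-h(a)=n^{-1}\sum_i\pm h_i(a_i)$ with independent fair
signs. By Hoeffding's inequality, $O$ is inaccurate with probability at most
$2|\calH|e^{-n\tau^2/8}$. Each inaccurate $O$ loses at most $3$.
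\end{proof}

\section{Embedding the reward sequence in a game}
\label{sec:tree}

We now prove Theorem~\ref{thm:main}(b). Write $\rho=\rho_\Phi(T)$, and use
Lemma~\ref{lem:dual} to fix $\nu$ with $\gamma_t(\nu)\ge\rho$ for all $t$. Set
\begin{equation}
 \tau=\frac{\delta}{32T},\quad
 s=\Bigl\lceil\frac{8\log m}{\tau^2}\Bigr\rceil,\quad
 \kappa=\frac{T\tau}{s},\quad
 p=\kappa2^{-m},\quad
 M=\Bigl\lceil\frac8{\delta^2}\Bigl(2s+\frac{4n^4T^5b}{p^4}\Bigr)\Bigr\rceil.
 \label{eq:parameters}
\end{equation}
The nodes of our tree are the sequences in $[M]^k$ for $0\le k\le T$. There
are $N\le2M^T$ of them, and $v^-$ denotes the parent of $v$.

We have $1/\kappa=O(T^2\delta^{-3}\log m)$. Condition \eqref{eq:players}
implies $T/\delta\le n$, so $\log M=O(m+\log(nb))$. Also $\kappa\le\tau^2/8$.
For large $C$, it follows that
\begin{equation}
 \frac{n\tau^2}{8}\ge\kappa n\ge3\log\frac{8NT}{\tau}.
 \label{eq:size}
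\end{equation}

\subsection{The public tree}

For a history $\omega=(r_1,\ldots,r_k)$ of positive probability, define
\[
 \Gamma_t(\omega,\alpha)
 =\E_\nu\bigl[r_t(\phi(\alpha))-r_t(\alpha)\bigm|r_{\le k}=\omega\bigr]\in[-1,1].
\]
Each node $v$ of depth $k$ receives a history $\omega_i(v)$ of length $k$ for
each player $i$. The root has the empty history. For any other node,
$\omega_i(v)$ extends $\omega_i(v^-)$ by one reward vector, drawn from its
conditional law under $\nu$ with fresh randomness for every pair $(i,v)$.

For a non-root node $v$ and $t\in[T]$, define a statistic $d^{v,t}$ by
\[
 d^{v,t}_i(\alpha)=\Gamma_t(\omega_i(v),\alpha)-\Gamma_t(\omega_i(v^-),\alpha).
\]
A profile $a$ \emph{exposes} $v$ if $d^{v,t}(a)\le-\tau$ for some $t$.
Informally, such a profile anticipates the rewards drawn at $v$.

\begin{lemma}[Choice of the tree]
\label{lem:tree}
The histories can be fixed so that:
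\begin{enumerate}[label=\textup{(\alph*)}]
\item every profile exposes fewer than $s$ nodes;
\item for every $t\in[T]$, every node $v$ of depth $t-1$, and every profile
$a$,
\[
 \frac1n\sum_{i=1}^n\Gamma_t(\omega_i(v),a_i)\ge\rho-\tau .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a profile $a$, distinct non-root nodes $v^1,\ldots,v^s$, and indices
$t_1,\ldots,t_s$. Reveal the reward vectors one at a time, in order of depth.
The $ns$ variables $d_i^{v^j,t_j}(a_i)$ are then martingale differences, and
each lies conditionally in an interval of length two. By the Azuma--Hoeffding
inequality, their sum is at most $-ns\tau$ with probability at most
$e^{-ns\tau^2/2}$. Hence (a) fails with probability at most
\[
 m^n(NT)^se^{-ns\tau^2/2}\le e^{-ns\tau^2/4}\le\tfrac18,
\]
by the choice of $s$ and \eqref{eq:size}.

For a node $v$ of depth $t-1$, the variables
$\min_\alpha\Gamma_t(\omega_i(v),\alpha)$ are independent across $i$ and have
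mean $\gamma_t(\nu)\ge\rho$. By Hoeffding's inequality, (b) fails with
probability at most $Ne^{-n\tau^2/2}\le1/8$.
\end{proof}

From now on the histories are fixed and public.

\subsection{Private tables and payoffs}

Apply Definition~\ref{def:path} with the nodes of depth less than $T$ as
cells and with each $c_k$ the identity. The alphabet is
$\{0,1\}^m\cup\{\bot\}$, where $\bot$ is a blank. A background entry is blank
with probability $1-\kappa$, and is otherwise uniform on $\{0,1\}^m$. The
non-blank background entries are the decoys. The symbol planted for player
$i$ at $V_{\le k}$ is the last reward vector of $\omega_i(V_{\le k+1})$.

Given $(O,a_O)$, call a non-root node $v$ \emph{flagged} if
$\widehat d^{\,v,t}(a)\le-2\tau$ for some $t$. The root is always flagged.
Player $i$ takes $G_i=X_i(v)$, where $v$ is the deepest flagged cell at which
her table is not blank. Ties are broken in a fixed order, and $G_i=0$ if
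there is no such cell. Her payoff \eqref{eq:payoff} is thus determined by her
own table and the public tree. Any protocol for games becomes a protocol on
tables.

Call the tables \emph{sparse} if every cell off the path is non-blank for at
most $2\kappa n$ players. By the Chernoff bound and \eqref{eq:size},
\begin{equation}
 \Prob(\text{the tables are not sparse})\le Ne^{-\kappa n/3}\le\delta/2.
 \label{eq:sparse}
\end{equation}
Let $\lambda_i$ be the conditional law of $\phi$ under $\nu$ given
$r_{\le T}=\omega_i(V)$. These deviations appear only in the analysis.

\begin{proposition}[Profiles that miss the leaf have large gain]
\label{prop:gain}
If the tables are sparse and $a$ does not expose the leaf $V$, then
$A(a)\ge\rho-\delta/2$.
\end{proposition}

\begin{proof}
For $t\in[T]$, let $g^t$ be the statistic
$g_i^t(\alpha)=\Gamma_t(\omega_i(V),\alpha)$. Let $\calH$ consist of these
statistics and all the $d^{v,t}$, so that $|\calH|\le NT$. Fix an accurate
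$O$. Every flagged non-root node is exposed, and every unflagged node $v$
satisfies $d^{v,t}(a)>-3\tau$ for all $t$.

Let $k$ be the greatest depth at which $V_{\le k}$ is flagged. The leaf is
not exposed, so $k<T$. Put $t=k+1$. Telescoping along the path and using
Lemma~\ref{lem:tree}(b),
\[
 g^t(a)=\frac1n\sum_{i=1}^n\Gamma_t(\omega_i(V_{\le k}),a_i)
 +\sum_{j=k+1}^Td^{V_{\le j},t}(a)
 \ge\rho-\tau-3T\tau .
\]

Fewer than $s$ non-root nodes are flagged. By sparsity, all but
$2\kappa sn=2T\tau n$ players are blank at every flagged cell off the path.
Each of these players selects the cell $V_{\le k}$. Her vector $G_i$ is then
the $t$th reward in $\omega_i(V)$, and therefore
$\gain_i(G_i,a_i)=g_i^t(a_i)$.

Apply Lemma~\ref{lem:split} with $\zeta=2T\tau$. Its last term is at most
$\tau$ by \eqref{eq:size}. Hence
\[
 A(a)\ge\rho-3\tau-11T\tau\ge\rho-\delta/2. \qedhere
\]
\end{proof}

\subsection{The round lower bound}

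\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Fix all coins of the protocol, and let $\mu_\pi$ be its output on transcript
$\pi$. Define
\[
 \psi(v,\pi)=\mu_\pi\bigl(\{a:\ a\text{ exposes the leaf }v\}\bigr).
\]
Lemma~\ref{lem:tree}(a) gives $\sum_{v_T}\psi(v,\pi)\le s$. By
Lemma~\ref{lem:path} and \eqref{eq:parameters},
$\E\psi(V,\Pi)\le\delta^2/8$. Thus $\psi(V,\Pi)\le\delta/4$ except with
probability $\delta/2$.

By \eqref{eq:sparse}, with probability at least $1-\delta$ this bound holds
and the tables are sparse. Proposition~\ref{prop:gain} and
\eqref{eq:certificate} then give $\gap_\Phi(\mu_\Pi)\ge\rho-\delta$. The
distribution of the game does not depend on the coins. Averaging over the
coins, we find one game in which the same bound holds with probability at
least $1-\delta$.
\end{proof}

\section{A two-action construction with fewer players}
\label{sec:binary}

The tree needs many players because it has $M^T$ leaves, and because one
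profile can activate decoys at $s$ nodes. With two actions we avoid both
costs. We use only $M$ sign vectors per layer, and all players read the same
cell. At a cell off the path, most rewards point away from the vector that
flagged it.

\begin{proof}[Proof of Theorem~\ref{thm:binary}(b)]
Take the actions to be $\pm1$, and write
$\langle x,y\rangle=n^{-1}\sum_ix_iy_i$. In this proof, set
\[
 \tau=\frac1{64\sqrt T},\qquad s=\lceil\tau^{-2}\rceil,\qquad
 M=\Bigl\lceil\frac{40}\tau\Bigl(2s+\frac{4n^4T^5b}{\tau^4}\Bigr)\Bigr\rceil .
\]
Since $T\le n$, we have $\log M=O(\log(2nb))$. For large $C$, the hypothesis
gives
\begin{equation}
 MTe^{-n\tau^2/8}\le\tau/12.
 \label{eq:binary-size}
\end{equation}

\emph{The game.}
Draw independent uniform vectors $\theta_{k,v}\in\{\pm1\}^n$ for $k\in[T]$
and $v\in[M]$, and make them public. Layer $0$ has one cell, the root, whose
background law is uniform on $\{\pm1\}$. For $1\le k<T$, the cells are the
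pairs $(k,v)$, and $c_k(v_{\le k})=(k,v_k)$. At such a cell $c$, the
background entry of player $i$ is $-\theta_{c,i}$ with probability $1-\tau$
and $\theta_{c,i}$ otherwise. Her planted symbol in layer $k$ is the $i$th
coordinate of $\theta_{k+1,V_{k+1}}$. This is an instance of
Definition~\ref{def:path} with $p=\tau$.

A non-root cell $c$ is flagged if
$\frac2n\sum_{j\in O}\theta_{c,j}a_j\ge20\tau$. Let $c^*$ be the first
flagged cell in the deepest layer that has one, or the root if there is none.
Every player uses the reward rule
\[
 G_i(\alpha)=\frac{1+X_i(c^*)\alpha}{2}.
\]

\emph{Typical instances.}
Let $z\in\{-1,0,1\}^n$ be the coordinatewise sign of $\sum_k\theta_{k,V_k}$.
Let $\lambda_i$ be the distribution on constant maps with mean $z_i$. We need
three properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $a$, fewer than $s$ indices $v$ satisfy
$\langle\theta_{T,v},a\rangle\ge19\tau$.
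\item For every $k$, we have $\langle\theta_{k,V_k},z\rangle\ge31\tau$, and
$\langle\theta_{k,v},z\rangle\le\tau$ whenever $v\ne V_k$.
\item At every cell $c$ off the path, $X_i(c)=-\theta_{c,i}$ for all but
$2\tau n$ players.
\end{enumerate}
By Hoeffding's inequality and a union bound, (i) fails with probability at
most $2^nM^se^{-180ns\tau^2}\le e^{-n\tau^2/8}$. For (ii), symmetry and
H\"older's inequality give
\[
 \E\langle\theta_{k,V_k},z\rangle=\frac{\E|S_T|}{T}
 \ge\frac{(\E S_T^2)^{3/2}}{T(\E S_T^4)^{1/2}}\ge\frac1{\sqrt{3T}}\ge32\tau .
\]
The vectors off the path are independent of $z$. Each of the $MT$
inequalities in (ii) therefore fails with probability at most
$e^{-n\tau^2/2}$. Each cell violates (iii) with probability at most
$e^{-\tau n/3}$. By \eqref{eq:binary-size}, all three properties hold except
with probability $\tau/4$.

\emph{The gain.}
Assume (ii) and (iii), and let $a$ satisfy
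$\langle\theta_{T,V_T},a\rangle<19\tau$. Write $X(c)=(X_i(c))_{i\le n}$. Let
$\calH$ contain the statistics $\langle\theta_c,a\rangle$ for non-root cells
and $g^c(a)=\frac12\langle X(c),z-a\rangle$ for all cells. Then
$|\calH|\le2MT$, and $\gain_i(G_i,a_i)=g^{c^*}_i(a_i)$ for every player. Fix
an accurate $O$.

Suppose that $c^*$ is the path cell in layer $k$, so that
$X(c^*)=\theta_{k+1,V_{k+1}}$. Its inner product with $a$ is less than
$21\tau$. This holds by the choice of $a$ if $k+1=T$, and otherwise because
no cell in layer $k+1$ is flagged. By (ii),
\[
 2g^{c^*}(a)\ge31\tau-21\tau=10\tau .
\]
Suppose instead that $c^*$ is off the path. It is flagged, so
$\langle\theta_{c^*},a\rangle\ge19\tau$. Each exceptional player in (iii)
changes $X_i(c^*)(z_i-a_i)$ by at most $4$. Hence
\[
 2g^{c^*}(a)\ge\langle\theta_{c^*},a\rangle-\langle\theta_{c^*},z\rangle-8\tau
 \ge10\tau .
\]
Lemma~\ref{lem:split}, with $x=5\tau$ and $\zeta=0$, and
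\eqref{eq:binary-size} now give $A(a)\ge3\tau$.

\emph{The output.}
Fix the coins of the protocol, and put
$\psi(v,\pi)=\mu_\pi(\{a:\langle\theta_{T,v_T},a\rangle\ge19\tau\})$. For
each choice of public vectors satisfying (i), Lemma~\ref{lem:path} gives
$\E\psi(V,\Pi)\le\tau/40$. Thus, except with probability $\tau/4+1/20<1/10$,
properties (i)--(iii) hold and $\psi(V,\Pi)\le\tau/2$. By
\eqref{eq:certificate}, the gap is then at least $2\tau=1/(32\sqrt T)$.
Averaging over the coins fixes one game, as before.
\end{proof}

\section{Matching protocols and explicit rates}
\label{sec:complete}

The two protocols below are versions of known procedures. We include them to
fix the number of rounds and the message length.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Choose $w\in\Delta_T$ and a learner whose weighted regret is at most
$\rho_\Phi(T)+\delta/2$. Each player runs a copy of this learner. She rounds
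its choice $x_{i,t}$ to a distribution $\tilde x_{i,t}$ whose entries are
multiples of $1/\lceil2m/\delta\rceil$, with $\ell_1$ error at most
$\delta/2$. Her reward vector is $r_{i,t}=u_i(\cdot,\tilde x_{-i,t})$.

The first choices do not depend on the game. In round $t\le R$, player $i$
computes $r_{i,t}$ and announces $\tilde x_{i,t+1}$. The output is
$\mu=\sum_tw_t\bigotimes_i\tilde x_{i,t}$. The gain of a deviation under
$\mu$ equals the weighted regret of the rounded choices, which is at most
$\rho_\Phi(T)+\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rates}]
By Theorem~\ref{thm:main}, $R_\Phi(\eps)\le R$ if $\rho_\Phi(R+1)<\eps$, and
$R_\Phi(\eps)>R$ if $\rho_\Phi(R+1)>\eps$. It remains to evaluate
$\rho_\Phi$.

For (a), we claim that
\begin{equation}
 \rho_\Phi(T)=\frac{\E|S_T|}{2T}=\frac{1+o(1)}{\sqrt{2\pi T}}.
 \label{eq:cover}
\end{equation}
Let the rewards be independent and uniform on $\{(1,0),(0,1)\}$, and let
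$\phi$ be the best action in hindsight, with ties broken at random. By
exchangeability, every $\gamma_t$ equals $\E|S_T|/(2T)$. This gives the lower
bound in \eqref{eq:cover}.

The upper bound is due to Cover~\cite{Cov65}. With $e_t=r_t(1)-r_t(2)$ and
$f_t=x_t(1)-x_t(2)$, the regret is $\frac12|\sum_te_t|-\frac12\sum_tf_te_t$.
Put $W_t(\xi)=\frac12\E|\xi+S_{T-t}|$. At $\xi=e_1+\cdots+e_{t-1}$, play
$f_t=W_t(\xi+1)-W_t(\xi-1)\in[-1,1]$. Convexity gives
$W_t(\xi+e_t)\le W_{t-1}(\xi)+f_te_t/2$, so the regret is at most $W_0(0)$.

For (b), the minimax external regret is $\Theta(\min\{T,\sqrt{T\log m}\})$;
see~\cite{CBL06}. The nonasymptotic lower bound follows by running the
two-action adversary on $\min\{T,\lfloor\log_2m\rfloor\}$ blocks of steps,
one for each bit of the action. Now apply Lemma~\ref{lem:dual}.

For (c), we use the lower bound of Peng and Rubinstein~\cite{PR23}; see
also~\cite{DDFG23}. It implies that, for an absolute constant $c>0$, every
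$T\ge2$, and all $m$ sufficiently large in terms of $T$, the minimax swap
regret is at least $cT/\log T$. Lemma~\ref{lem:dual} gives
$\rho_\Phi(T)\ge c/(2\log T)$, which exceeds $\eps$ for $T<e^{c/(2\eps)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binary}(a)]
The bound $O(\eps^{-2})$ follows from Theorem~\ref{thm:main}(a) and
\eqref{eq:cover}. For the other bound, we use the dual argument
of~\cite{PR08} with centroids in place of ellipsoids.

Let $K_0$ be the simplex indexed by the $2n$ pairs $(i,\alpha)$. For a
product distribution $x$, put $g(x)_{i,\alpha}=u_i(\alpha,x_{-i})-u_i(x)$. In
round $t$, let $y_t$ be the centroid of $K_{t-1}$, and let $x_t$ have
$x_{t,i}(\alpha)$ proportional to $(y_t)_{i,\alpha}$. Then
$y_t\cdot g(x_t)=0$. The players announce $\tilde g_t\in[-1,1]^{2n}$ within
$\eps/4$ of $g(x_t)$ in every coordinate, and set
\[
 K_t=K_{t-1}\cap\{y:\ y\cdot\tilde g_t\ge\eps/2\}.
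\]
This cuts off the centroid. By Gr\"unbaum's theorem~\cite{Gru60}, a
half-space that omits the centroid of a convex body contains at most a
fraction $1-1/e$ of its volume. After $O(n\log(2/\eps))$ rounds, the volume
of $K_t$ is therefore less than $(\eps/8)^{2n-1}$ times that of $K_0$, and
the players stop.

If some $y\in K_0$ had $y\cdot\tilde g_t\ge3\eps/4$ in every round, the final
body would contain $(1-\eps/8)y+(\eps/8)K_0$, contradicting the volume bound.
By the minimax theorem, some convex combination of the $\tilde g_t$ has every
coordinate at most $3\eps/4$. The same combination of the $x_t$ has gap at
most $\eps$.
\end{proof}

\section{Discussion and limitations}

No-regret learning reduces equilibrium computation to online learning.
Theorem~\ref{thm:main} gives a converse with no loss in the number of rounds.
When there are many players, a protocol gains nothing from the fact that the
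game is fixed, from each player's full knowledge of her own payoffs, or from
subexponential messages. Any future adversarial lower bound for
$\Phi$-regret, as defined in \eqref{eq:regret}, transfers to rounds through
Lemma~\ref{lem:dual}. The bounds also limit parallel algorithms: a batch of
$Q$ payoff queries, answered to $q$ bits per player, is one round with
$b=Qq$.

The lower bounds require many players, as the fast rates for self-play show
they must. Condition \eqref{eq:players} is polynomial, but we do not claim
that it is optimal. Only for two actions do we determine the dependence on
$n$, and there a factor of $\log n\log(1/\eps)$ remains at high accuracy. Our
hard games have exponentially long descriptions. They say nothing about
polymatrix games or other succinct classes, where a player can announce her
whole payoff function in one round. The round complexity for a fixed number
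of players with many actions is also not settled here.

\begin{thebibliography}{99}
\small

\bibitem{AABR09} J.~Abernethy, A.~Agarwal, P.~Bartlett, and A.~Rakhlin.
A stochastic view of optimal regret through minimax duality. COLT, 2009.

\bibitem{ANRW15} N.~Alon, N.~Nisan, R.~Raz, and O.~Weinstein.
Welfare maximization with limited interaction. FOCS, 2015.

\bibitem{AKS24} I.~Anagnostides, A.~Kalavasis, and T.~Sandholm.
Computational lower bounds for regret minimization in normal-form games.
arXiv:2411.01721, 2024.

\bibitem{ACK19} S.~Assadi, Y.~Chen, and S.~Khanna.
Polynomial pass lower bounds for graph streaming algorithms. STOC, 2019.

\bibitem{BB13} Y.~Babichenko and S.~Barman.
Query complexity of correlated equilibrium. arXiv:1306.2437, 2013.

\bibitem{BM07} A.~Blum and Y.~Mansour.
From external to internal regret. \emph{J. Mach. Learn. Res.}, 8, 2007.

\bibitem{CBL06} N.~Cesa-Bianchi and G.~Lugosi.
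\emph{Prediction, Learning, and Games}. Cambridge University Press, 2006.

\bibitem{Cov65} T.~Cover.
Behavior of sequential predictors of binary sequences.
Fourth Prague Conference on Information Theory, 1965.

\bibitem{DDFG23} Y.~Dagan, C.~Daskalakis, M.~Fishelson, and N.~Golowich.
From external to swap regret 2.0: an efficient reduction and oblivious
adversary for large action spaces. arXiv:2310.19786, 2023.

\bibitem{DDK11} C.~Daskalakis, A.~Deckelbaum, and A.~Kim.
Near-optimal no-regret algorithms for zero-sum games. SODA, 2011.

\bibitem{DFG21} C.~Daskalakis, M.~Fishelson, and N.~Golowich.
Near-optimal no-regret learning in general games. NeurIPS, 2021.

\bibitem{DG20} J.~Diakonikolas and C.~Guzm\'an.
Lower bounds for parallel and randomized convex optimization.
\emph{J. Mach. Learn. Res.}, 21, 2020.

\bibitem{DNO14} S.~Dobzinski, N.~Nisan, and S.~Oren.
Economic efficiency requires interaction. STOC, 2014.

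\bibitem{FV97} D.~Foster and R.~Vohra.
Calibrated learning and correlated equilibrium.
\emph{Games Econ. Behav.}, 21, 1997.

\bibitem{GK17} A.~Ganor and Karthik C.~S.
Communication complexity of correlated equilibrium in two-player games.
arXiv:1704.01104, 2017.

\bibitem{GP13} P.~Goldberg and A.~Pastink.
On the communication complexity of approximate Nash equilibria.
arXiv:1302.3793, 2013.

\bibitem{GJ03} A.~Greenwald and A.~Jafari.
A general class of no-regret learning algorithms and game-theoretic
equilibria. COLT, 2003.

\bibitem{Gru60} B.~Gr\"unbaum.
Partitions of mass-distributions and of convex bodies by hyperplanes.
\emph{Pacific J. Math.}, 10, 1960.

\bibitem{HM10} S.~Hart and Y.~Mansour.
How long to equilibrium? The communication complexity of uncoupled
equilibrium procedures. \emph{Games Econ. Behav.}, 69, 2010.

\bibitem{HMC00} S.~Hart and A.~Mas-Colell.
A simple adaptive procedure leading to correlated equilibrium.
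\emph{Econometrica}, 68, 2000.

\bibitem{HN13} S.~Hart and N.~Nisan.
The query complexity of correlated equilibria. arXiv:1305.4874, 2013.

\bibitem{JLB15} A.~X.~Jiang and K.~Leyton-Brown.
Polynomial-time computation of exact correlated equilibrium in compact games.
\emph{Games Econ. Behav.}, 91, 2015.

\bibitem{Jin26} J.~Jin.
A tight lower bound for smooth nonconvex stochastic optimization with bounded
gradient noise. arXiv preprint, August 2026.

\bibitem{LFO26} M.~Liu, G.~Farina, and A.~Ozdaglar.
Constant individual regret in general games. arXiv:2608.31166, 2026.

\bibitem{Nem94} A.~Nemirovski.
On parallel complexity of nonsmooth convex optimization.
\emph{J. Complexity}, 10, 1994.

\bibitem{NW93} N.~Nisan and A.~Wigderson.
Rounds in communication complexity revisited. \emph{SIAM J. Comput.}, 22, 1993.

\bibitem{PR08} C.~Papadimitriou and T.~Roughgarden.
Computing correlated equilibria in multi-player games. \emph{J. ACM}, 55, 2008.

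\bibitem{PR23} B.~Peng and A.~Rubinstein.
Fast swap regret minimization and applications to approximate correlated
equilibria. STOC, 2024. arXiv:2310.19647.

\bibitem{Sha14} O.~Shamir.
Fundamental limits of online and distributed algorithms for statistical
learning and estimation. NeurIPS, 2014.

\bibitem{SP26} A.~Soleymani and G.~Piliouras.
Multiplicative optimism for constant regret in games. arXiv:2609.21976, 2026.

\bibitem{SALS15} V.~Syrgkanis, A.~Agarwal, H.~Luo, and R.~Schapire.
Fast convergence of regularized learning in games. NeurIPS, 2015.

\bibitem{Tsu26} T.~Tsuchiya.
Minimax optimal regret in matrix games. arXiv:2611.31149, 2026.

\end{thebibliography}

\end{document}
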